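\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{{\bar\alpha}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Sharp Time Regularity for Fully Non-Linear Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"older, $L^q$ and BMO estimates for the time derivative of solutions of non-convex, uniformly parabolic equations whose operator is $C^{1/2}$ in space and time. The exponent $1/2$ is optimal in each variable separately. The example for the space variable also shows that viscosity solutions of uniformly elliptic equations with $C^\beta$ coefficients, $\beta<1/2$, need not be unique.
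\end{abstract}
\subjclass{35B45, 35B65, 35D40, 35J60, 35K55}
\keywords{Regularity in time, Calder\'on-Zygmund estimates, Isaacs equations, non-uniqueness}

\maketitle

\section{Introduction}

This paper is about the time derivative of viscosity solutions to
\begin{equation}\label{eq:main}
u_t-F(D^2u,Du,x,t)=f(x,t)\quad\text{in } Q_1=B_1\times(-1,0],
\end{equation}
where $F$ is uniformly elliptic and need not be convex or concave. We begin with what is known.

If the equations with frozen coefficients have second derivative estimates, then perturbation theory controls $u_t$ together with $D^2u$ \cite{CC,W1,W2}. This covers convex operators, two space variables \cite{An}, and ellipticity ratio close to one \cite{dSS}. In general the Hessian is unbounded \cite{NV}, and the same theory stops at $C^{1,\alpha}$, which is little more than half a derivative in time \cite{W2,Kr1}.

Chang-Lara and Kriventsov \cite{CK} proved that $f\in C^\gamma$ nevertheless implies $u_t\in C^\gamma$ for $\gamma$ below the Krylov-Safonov exponent $\ba$, provided that $F$ is independent of $t$ and Lipschitz in $x$. For bounded $f$ they obtained every H\"older exponent below one in time. They asked whether $F$ may depend on $t$, and what happens as $\gamma$ tends to $0$ or to $\ba$. Later work treats non-local equations \cite{CK2} and equations of $p$-Laplace type \cite{LLYZ,LY}. We know of no estimate on $u_t$ for general time-dependent $F$, and of no Calder\'on-Zygmund estimate on $u_t$ for general $F$, even for $F=F(M)$.

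We measure the regularity of the operator by the hypothesis
\begin{equation}\label{eq:H}\tag{H}
|F(M,p,x,t)-F(M,p,y,s)|\le L\big(|x-y|^\beta+|t-s|^\theta\big)(1+|M|+|p|).
\end{equation}
Below, $q_0<n+1$ is the universal exponent of Theorem \ref{thm:CKS}.

\begin{theorem}\label{thm:main}
Let $F$ be uniformly elliptic with $F(0,0,x,t)=0$, and let it satisfy \eqref{eq:H} with $\beta,\theta\in(0,1/2]$. Set
\[
\kappa:=\min\Big\{2\theta,\frac{\beta}{1-\beta}\Big\},\qquad \gamma_*:=\kappa+\ba-1 .
\]
Let $f$ be continuous, let $u$ be a bounded viscosity solution of \eqref{eq:main}, and put $\cN:=1+\sup_{Q_1}|u|$.
\begin{enumerate}
\item[(a)] If $0<\gamma<\gamma_*$ and $f\in C^\gamma(Q_1)$, then $u_t$ exists pointwise in $Q_{1/2}$ and
\[
\|u_t\|_{C^\gamma(Q_{1/2})}\le C\big(\cN+\|f\|_{C^\gamma(Q_1)}\big).
\]
\item[(b)] If $\gamma_*>0$ and $q_0<q<\infty$, then the distributional derivative satisfies
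\[
\|u_t\|_{L^q(Q_{1/2})}\le C\big(\cN+\|f\|_{L^q(Q_1)}\big),\qquad
[u_t]_{BMO(Q_{1/2})}\le C\big(\cN+\sup_{Q_1}|f|\big).
\]
\item[(c)] If $0<\nu<\min\{1,1+\gamma_*/2\}$, then for $(x,t),(x,s)\in Q_{1/2}$,
\[
|u(x,t)-u(x,s)|\le C\big(\cN+\sup_{Q_1}|f|\big)|t-s|^\nu .
\]
\end{enumerate}
The constants depend only on $n,\lambda,\Lambda,L,\beta,\theta$ and on $\gamma$, $q$ or $\nu$. In particular, if $\beta=\theta=1/2$, then \textup{(b)} holds and \textup{(a)} holds for every $\gamma\in(0,\ba)$.
\end{theorem}

Neither exponent $1/2$ can be lowered, even when $f=0$.

\begin{theorem}\label{thm:sharp}
In each of the following cases there are a uniformly elliptic $F$ with $F(0,\cdot)=0$, a constant $c>0$, and a bounded viscosity solution of $u_t=F$ in $B_1\times(-1,1)$ such that
\begin{equation}\label{eq:bad}
u(x,t)=u(x,0)\ \text{ for } t\le0,\qquad u(x,t)-u(x,0)\ge ct^\nu\ \text{ for } |x|^2\le t\le c.
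\end{equation}
\begin{enumerate}
\item[(i)] $0<\theta<\frac12$, $\frac12+\theta<\nu<1$ and $n\ge5$. Here $F=F(M,t)$ is an Isaacs operator whose coefficients are $C^\theta$ in $t$.
\item[(ii)] $0<\beta<\frac12$, $\frac1{2(1-\beta)}<\nu<1$, and $n$ is a suitable dimension depending on $\beta$ and $\nu$. Here $F=F(M,x)$ and $|F(M,x)-F(M,y)|\le L|x-y|^\beta|M|$.
\end{enumerate}
\end{theorem}

By H\"older's inequality, \eqref{eq:bad} implies that $u_t\notin L^q_{loc}$ for $q>(n+2)/(2-2\nu)$. So the estimates on $u_t$ hold in all dimensions and for all ellipticity constants if and only if $\beta\ge1/2$ and $\theta\ge1/2$. When $\kappa<1$, the largest H\"older exponent in time that is valid in this generality is exactly $(1+\kappa)/2$.

For the operators of \cite{CK} the constants do not involve $L$.

\begin{theorem}\label{thm:aut}
Let $F=F(M,p,x)$ be uniformly elliptic and satisfy \eqref{eq:H} with $\beta=1$. Then \textup{(a)} and \textup{(b)} of Theorem \ref{thm:main} hold with $\gamma_*=\ba$, with $\cN=\sup_{Q_1}|u|$, with constants independent of $L$, and with $\sup_x[f(x,\cdot)]_{C^{\gamma/2}(-1,0]}$ in place of $\|f\|_{C^\gamma(Q_1)}$.
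\end{theorem}

Part (a) of this statement is the theorem of \cite{CK}. Part (b) is new, and it supplies the endpoint $\gamma=0$, where $u_t$ may be unbounded already for the heat equation.

As in \cite{CK}, we seek a decay of oscillation for $u_t$ and ask nothing of $D^2u$. To this end we measure the distance from $u$ to the functions $b(x)+\tau t$, with $b$ arbitrary. The key point is that changing the operator by $\e(1+|M|+|p|)$ changes the solution by only $O(\e)$. Indeed, after doubling variables the two Hessians differ by a term which is quadratic in one of them, and this term absorbs the error. That observation is due to Ishii and Lions \cite{IL}, and linear dependence on the coefficients is known for the Cauchy problem with Lipschitz data \cite{JK}. Lemma \ref{lem:stab} gives a local version that allows one irregular operator and an $L^q$ source, and also compares time derivatives on a set of positive measure. At scale $r$ the operator is within $r^\kappa$ of a time-independent Lipschitz one, and $u$ is within $r^{1+\alpha}$ of an affine function. The total error $r^{1+\alpha+\kappa}$ is smaller than $r^2$ precisely when $\kappa+\alpha>1$.

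Some questions remain. We do not treat the endpoint $\gamma=\gamma_*$. The ellipticity ratio in Theorem \ref{thm:sharp} is large, and in part (ii) so is the dimension. We do not determine the thresholds for fixed $n,\lambda,\Lambda$.

\subsection{Applications to fully non-linear elliptic equations}

Viscosity solutions of the Dirichlet problem for a uniformly elliptic operator are unique if the dependence on $x$ is $C^\beta$ with $\beta>1/2$ \cite{IL}. For Isaacs equations, exponents slightly below $1/2$ are also known to suffice \cite{Kr2}. Uniqueness fails for linear equations with measurable coefficients \cite{Na,Sa}. As far as we know, no counterexample with continuous coefficients was available. The construction behind Theorem \ref{thm:sharp}(ii) provides one.

\begin{theorem}\label{thm:ell}
\begin{enumerate}
\item[(a)] For every $\beta\in(0,1/2)$ there are $n$ and a uniformly elliptic $F$, with $F(0,x)=0$ and $|F(M,x)-F(M,y)|\le L|x-y|^\beta|M|$, such that $F(D^2u,x)=0$ has infinitely many viscosity solutions in $C(\overline B_1)$ with the same boundary values.
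\item[(b)] Let $n=648$. For every $q>0$ there are a uniformly elliptic $G$ and a viscosity solution of $G(D^2V)=0$ in $B_1$, smooth outside a closed null set, such that $|D^2V|^q$ is not locally integrable. In particular, solutions need not belong to $W^{2,1}_{loc}$.
\end{enumerate}
\end{theorem}

Part (b) should be compared with the $W^{2,\e}$ estimate, in which $\e$ depends on the ellipticity \cite{CC,ASS}. The examples of \cite{NV} have an isolated singularity and lie in $W^{2,n}$. Chu \cite{Chu} has constructed $C^{1,1}$ solutions with very large singular sets. We need instead a Hessian that blows up at a nearly maximal rate on a set of nearly full dimension. Our construction is related in spirit to laminate constructions for linear equations with measurable coefficients, for which see the solutions of unbounded variation of Le, Sun and Tran \cite{LST}. Here the differences of the Hessians at \emph{all pairs} of points must be indefinite.

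\section{Preliminaries}

We write $X=(x,t)$, $Q_r(X)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0)$. The parabolic boundary is denoted by $\partial_p$. H\"older norms on cylinders refer to the distance $|x-y|+|t-s|^{1/2}$, and $|M|^2=\tr M^2$. We set
\[
\partial_hu(x,t):=\frac{u(x,t)-u(x,t-h)}h .
\]
A parabolic cube of side $l$ with top center $X_R=(x,t)$ is a set of the form $R=(x+(-l/2,l/2]^n)\times(t-l^2,t]$. The seminorm $[w]_{BMO(Q)}$ is the supremum of $\inf_a|R|^{-1}\int_R|w-a|$ over the parabolic cubes $R\subset Q$.

Let $\cM^+(M)$ and $\cM^-(M)$ be the supremum and the infimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$. A continuous $F$ is uniformly elliptic if
\[
F(M,p,x,t)-F(M',p',x,t)\le\cM^+(M-M')+\Lambda|p-p'|
\]
for all values of the arguments. Constants depending only on $n,\lambda,\Lambda$ are called universal. We abbreviate
\[
\cP^\pm w:=w_t-\cM^\pm(D^2w)\mp\Lambda|Dw|.
\]

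Equations and inequalities are meant in the viscosity sense. We use the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. In doing so we omit the usual term $\e/(T-t)$, $\e\to0$, which keeps maxima away from the final time $T$.

We call an operator $H$ \emph{regular} if it is uniformly elliptic and satisfies \eqref{eq:H} with $\beta=1$. If $w_1$ is a subsolution and $w_2$ a supersolution of $w_t=H$ with $H$ regular, then $\cP^+(w_1-w_2)\le0$. Consequently the comparison principle holds, and the Dirichlet problem in a cylinder with continuous data has a unique solution \cite{IL,CIL}.

We rely on three classical estimates.

\begin{theorem}[Krylov-Safonov; see \cite{W1,IS}]\label{thm:KS}
There are universal $\ba\in(0,1)$ and $C$ such that $\cP^+w\le0\le\cP^-w$ in $Q_1$ implies $\|w\|_{C^\ba(Q_{1/2})}\le C\sup_{Q_1}|w|$.
\end{theorem}

\begin{theorem}[Aleksandrov-Bakelman-Pucci-Krylov-Tso; see \cite{W1,IS}]\label{thm:ABP}
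Let $z\in C(\overline Q_1)$ satisfy $z_t-\cM^-(D^2z)\ge-A$ in $Q_1$ and $z\ge0$ on $\partial_pQ_1$, where $A>0$. Extend $\min\{z,0\}$ by zero to $Q_2$. Let $\Gamma_z$ be the largest function below it that is convex in $x$ and non-increasing in $t$. Then
\[
-\inf_{Q_1} z\le CA\,|\{z=\Gamma_z\}\cap Q_1|^{1/(n+1)}
\]
with $C$ universal.
\end{theorem}

\begin{theorem}[\cite{CKS}, with the Evans-Krylov theorem]\label{thm:CKS}
There is a universal $q_0\in(1,n+1)$ with the following property. If $q>q_0$ and $g\ge0$ is smooth on $\overline Q_1$, then the solution of $\cP^+\psi=g$ in $Q_1$ with $\psi=0$ on $\partial_pQ_1$ is classical and non-negative, and
\[
\sup_{Q_1}\psi+\|\psi_t\|_{L^q(Q_{3/4})}\le C(q)\|g\|_{L^q(Q_1)} .
\]
\end{theorem}

\section{Freezing the Time Variable}\label{sec:freeze}

In this section we compare $u$, on each small cylinder, with a solution of a time-independent equation. The outcome is Proposition \ref{prop:decay}, on which all the positive results rest. We fix $\bar q>q_0$, and put $\rho:=1/(32\sqrt n)$ and $W:=1+|M|+|p|$.

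The first lemma contains the quadratic gain, as in \cite{IL}.

\begin{lemma}\label{lem:double}
Let $G,H$ be uniformly elliptic. Let $w_1$ be a subsolution of $w_t=G$, $w_2$ a supersolution of $w_t=H$, and $\phi$ a smooth function. Suppose that
\[
w_1(x,t)-w_2(y,t)-\frac{|x-y|^2}{2\delta}-\phi(x,t)
\]
has a local maximum at $(x,y,t)$, and that $|G(M,p,x,t)-H(M,p,y,t)|\le\e W$ for all $M,p$. Then
\[
\cP^+\phi(x,t)\le \frac{3\e^2}{2\lambda\delta}+\e\Big(1+\frac{|x-y|}\delta\Big).
\]
\end{lemma}

\begin{proof}
Let $p=(x-y)/\delta$. The theorem on sums gives $a\in\R$ and matrices $Y_1,Y_2$ with operator norms at most $3/\delta$ such that
\begin{gather*}
a+\phi_t\le G(Y_1+D^2\phi,p+D\phi,x,t),\qquad a\ge H(Y_2,p,y,t),\\
Y_1\xi\cdot\xi-Y_2\xi'\cdot\xi'\le\tfrac3\delta|\xi-\xi'|^2\quad\text{for all }\xi,\xi'.
\end{gather*}
Taking $\xi'=\xi-\frac\delta6Y_2\xi$ we get
\[
(Y_1-Y_2)\xi\cdot\xi\le\Big(-\frac\delta3+\frac\delta{12}+\frac\delta{12}\Big)|Y_2\xi|^2=-\frac\delta6|Y_2\xi|^2.
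\]
Hence $\cM^+(Y_1-Y_2)\le-\lambda\delta|Y_2|^2/6$. Subtracting the two viscosity inequalities gives
\[
\cP^+\phi\le\e(1+|Y_2|+|p|)-\lambda\delta|Y_2|^2/6 .
\]
It remains to maximize in $|Y_2|$.
\end{proof}

The next lemma is the key step. The derivative $v_t$ in its statement exists by Lemma \ref{lem:aut}.

\begin{lemma}\label{lem:stab}
There are $\eta_0,c,C>0$ with the following property. Let $G$ be uniformly elliptic and let $H=H(M,p,x)$ be regular. Let $u,g\in C(\overline Q_1)$ satisfy $u_t-G(D^2u,Du,x,t)=g$ in $Q_1$, and let $\eta>0$ satisfy $\|g\|_{L^{\bar q}(Q_1)}\le\eta$. Assume one of the following.
\begin{enumerate}
\item[(I)] $G=H$.
\item[(II)] $|u|\le1$, $\eta\le\eta_0$, $|G-H|\le\eta W$, and
\begin{align*}
|G(M,p,x,t)-G(M,p,y,t)|&\le|x-y|^\beta W,\\
|H(M,p,x)-H(M,p,y)|&\le|x-y|W .
\end{align*}
\end{enumerate}
Let $v$ solve $v_t=H(D^2v,Dv,x)$ in $Q_{1/2}$ with $v=u$ on $\partial_pQ_{1/2}$. Then $|u-v|\le C\eta$ in $Q_{1/2}$. Moreover, there are sets $\Gamma^\pm\subset Q_\rho$ with $|\Gamma^\pm|\ge c$ such that
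\[
\pm\partial_hu\le\sup_{Q_{1/4}}(\pm v_t)+C\eta\quad\text{on }\Gamma^\pm,\quad\text{for all }0<h<\rho^2/2 .
\]
The constants depend only on $n,\lambda,\Lambda,\bar q$ and, in case \textup{(II)}, on $\beta$.
\end{lemma}

\begin{proof}
Take $\psi$ from Theorem \ref{thm:CKS}, for a smooth majorant of $|g|$ with $L^{\bar q}$ norm at most $2\eta$. Then $0\le\psi\le C\eta$. By ellipticity, $\underline u=u-\psi$ is a subsolution and $\overline u=u+\psi$ is a supersolution of $w_t=G$. The hypotheses are invariant under $u\mapsto-u$, so in each step we treat only one sign.

\emph{Step 1: the uniform bound.} In case (I), comparison gives $\underline u\le v$. In case (II), Lemma \ref{lem:lip} applied to $\underline u\le\overline u$ gives
\begin{equation}\label{eq:alip}
|u(x,t)-u(y,t)|\le C(|x-y|+\eta)\quad\text{in }\overline Q_{3/4},
\end{equation}
and the same bound holds for $\underline u$. We maximize
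\[
\underline u(x,t)-v(y,t)-\frac{|x-y|^2}{2\eta}-A\eta(t+1)
\]
over $x\in\overline B_{3/4}$ and $(y,t)\in\overline Q_{1/2}$. At a maximum point, comparing with the choice $x=y$ gives $|x-y|^2\le C\eta(|x-y|+\eta)$. Thus $|x-y|\le C\eta$, and $x\in B_{3/4}$ if $\eta_0$ is small.

Suppose that $(y,t)\notin\partial_pQ_{1/2}$. Then Lemma \ref{lem:double}, with $\delta=\eta$ and $\e=\eta+|x-y|\le C\eta$, gives $A\eta\le C\eta$. This is false for $A$ large. Hence $v(y,t)=u(y,t)$, and the maximum is at most $C\eta$ by \eqref{eq:alip}. Therefore $u-v\le C\eta$.

\emph{Step 2: the set $\Gamma^+$.} In case (I) put $\hat v=v$. In case (II) put
\[
\hat v(x,t)=\max_{y\in\overline B_{1/2}}\Big(v(y,t)-\frac{|x-y|^2}{2\eta}\Big),\qquad (x,t)\in\overline Q_{1/8}.
\]
By Step 1, $v$ also satisfies \eqref{eq:alip} in $\overline Q_{1/2}$. So every maximizer has $|x-y|\le C\eta<1/8$, and $|\hat v-v|\le C\eta$. Using at time $t-h$ a maximizer for time $t$, we see that $\partial_h\hat v\le\sup_{Q_{1/4}}v_t$.

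In both cases $w=\overline u-\hat v$ satisfies
\[
|w|\le C\eta,\qquad\cP^-w\ge-C\eta\qquad\text{in }Q_{1/8}.
\]
In case (I) this is because $H$ is regular. In case (II), let $w-\phi$ have a local minimum at $(x,t)$ and let $y$ be a maximizer. Then $-\overline u(x,t)+v(y,t)-|x-y|^2/(2\eta)+\phi(x,t)$ has a local maximum at $(x,y,t)$. Lemma \ref{lem:double}, applied to $-\overline u$ and $-v$, gives $\cP^-\phi\ge-C\eta$.

By Lemma \ref{lem:contact}, rescaled to $Q_\rho$, there is a set of measure at least $2c$ on which $\partial_hw\le C\eta$ for all $h<\rho^2/2$. Since $\|\psi_t\|_{L^1(Q_{3/4})}\le C\eta$, the maximal inequality in $t$ shows that $\sup_{h<\rho^2/2}|\partial_h\psi|\le C\eta$ on $Q_\rho$ outside a set of measure $c$. We remove that set and use $u=w+\hat v-\psi$.
\end{proof}

From now on $u$ is as in Theorem \ref{thm:main} or Theorem \ref{thm:aut}, and $u\not\equiv0$. We call $Q=Q_r(X_0)$ \emph{admissible} if $X_0\in Q_{3/4}$ and $r\le r_0$. Here $r_0\le1/8$ is small, and $r_0=1/8$ in Theorem \ref{thm:aut}. We write $\|f\|_Q=(r^{-n-2}\int_Q|f|^{\bar q})^{1/\bar q}$.

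Given an affine function $P(x)$, a number $S>0$ and a function $f_0(x)$, set
\[
\tilde u(x,t)=S^{-1}(u-P)(x_0+rx,t_0+r^2t).
\]
It solves $\tilde u_t-G=g$ in $Q_1$, where
\begin{equation}\label{eq:scale}
\begin{gathered}
G=\frac{r^2}S\Big[F\Big(\frac S{r^2}M,\frac Srp+DP,x_0+rx,t_0+r^2t\Big)+f_0(x_0+rx)\Big],\\
\|g\|_{L^{\bar q}(Q_1)}=\frac{r^2}S\|f-f_0\|_Q .
\end{gathered}
\end{equation}
The operator $G$ is uniformly elliptic, with Lipschitz constant $\Lambda r$ in $p$. If $f_0$ is constant and $S\ge r^2(1+|DP|)$, then for $x,y\in B_2$,
\begin{equation}\label{eq:Gmod}
|G(M,p,x,t)-G(M,p,y,s)|\le L\big(r^\beta|x-y|^\beta+r^{2\theta}|t-s|^\theta\big)W .
\end{equation}

We need the pointwise $C^{1,\alpha}$ estimate of Caffarelli and Wang \cite{CC,W2} in the following form. Fix $\alpha\in(0,\ba)$, and let
\[
B(Q_r(X_0)):=\cN+\sup_{r\le s\le r_0}\|f\|_{Q_s(X_0)} .
\]

\begin{lemma}\label{lem:c1a}
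In the setting of Theorem \ref{thm:main}, if $r_0$ is small enough, then for every admissible $Q$ there is an affine $P$ with $|DP|+r^{-1-\alpha}\sup_Q|u-P|\le CB(Q)$.
\end{lemma}

\begin{proof}
Let $B=B(Q)$, $r_k=\mu^kr_0$ and $S_k=Br_0^{-2}r_k^{1+\alpha}$. Starting with $P_0=0$, and as long as $r_k\ge r$, we construct affine functions with
\[
|u-P_k|\le S_k\ \text{ in } Q_{r_k}(X_0),\qquad |DP_{k+1}-DP_k|\le CS_k/r_k .
\]
Given $P_0,\dots,P_k$, we have $|DP_k|\le C(\mu)Br_0^{\alpha-2}$. So $S_k\ge r_k^2(1+|DP_k|)$ if $r_0$ is small in terms of $\mu$. We use \eqref{eq:scale} with $r_k,P_k,S_k$ and $f_0=0$, and take $H(M)=G(M,0,0,0)$. Then $\|g\|_{L^{\bar q}}\le r_0$. By \eqref{eq:Gmod}, case (II) of Lemma \ref{lem:stab} applies with $\eta=\min\{\eta_0,\mu^2\}$ if $r_0$ is small.

By Lemma \ref{lem:aut}, in $Q_\mu$ the function $v$ is within $C\mu^{1+\ba}$ of an affine function with slope at most $C$. Hence so is $\tilde u$. We fix $\mu$ with $C\mu^{1+\ba}\le\mu^{1+\alpha}$ and scale back to obtain $P_{k+1}$.
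\end{proof}

For an admissible cylinder $Q$ of radius $r$ we define the excess
\[
E(Q):=r^{-2}\min_{\tau\in\R}\ \sup_{(x,t),(x,s)\in Q}|u(x,t)-u(x,s)-\tau(t-s)|,
\]
and we let $\tau_Q$ be a minimizer. Thus
\begin{equation}\label{eq:slope}
|\partial_hu(x,t)-\tau_Q|\le r^2E(Q)/h\quad\text{if }(x,t),(x,t-h)\in Q .
\end{equation}
The error made by freezing the equation is measured by
\begin{align}
\eta(Q)&:=\min_{f_0\in\R}\|f-f_0\|_Q+r^{\kappa+\alpha-1}B(Q)&&\text{in Theorem \ref{thm:main}},\label{eq:eta1}\\
\eta(Q)&:=\inf_{f_0=f_0(x)\text{ Lipschitz}}\|f-f_0\|_Q+r\cN&&\text{in Theorem \ref{thm:aut}}.\label{eq:eta2}
\end{align}

\begin{proposition}\label{prop:decay}
Let $Q=Q_r(X_0)$ be admissible.
\begin{enumerate}
\item[(a)] For every real $\gamma<\ba$,
\[
r^{-\gamma}E(Q)\le C\Big(\cN+\sup_{r\le s\le r_0}s^{-\gamma}\eta(Q_s(X_0))\Big).
\]
\item[(b)] There are sets $\Gamma^\pm\subset Q_{\rho r}(X_0)$ with $|\Gamma^\pm|\ge cr^{n+2}$ on which
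\[
\pm(\partial_hu-\tau_Q)\le C\big(E(Q)+\eta(Q)\big)\quad\text{for all }0<h<\rho^2r^2/2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the setting of Theorem \ref{thm:aut}, we use \eqref{eq:scale} with $P=0$, $S=r^2$ and a nearly optimal $f_0$, and apply case (I) of Lemma \ref{lem:stab} with $\eta=\eta(Q)$.

In the setting of Theorem \ref{thm:main}, we take the optimal constant $f_0$, the function $P$ of Lemma \ref{lem:c1a}, and
\[
S=\sup_Q|u-P|+r^2(1+|DP|)+2\eta_0^{-1}r^2\|f-f_0\|_Q .
\]
Let $H$ be the mollification of $G(M,p,\cdot,0)$ in $x$ at scale $\sigma$. By \eqref{eq:Gmod}, its Lipschitz constant in $x$ is at most $C_0Lr^\beta\sigma^{\beta-1}W$, and $|G-H|\le L(r^\beta\sigma^\beta+r^{2\theta})W$. We choose $\sigma=(C_0Lr^\beta)^{1/(1-\beta)}$. Then the first bound equals $W$ and the second is at most $Cr^\kappa W$. For small $r_0$, case (II) applies with
\[
\eta=Cr^\kappa+r^2S^{-1}\|f-f_0\|_Q\le\eta_0 ,
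\]
and Lemma \ref{lem:c1a} gives $S\eta\le Cr^2\eta(Q)$.

In either setting, scaling back produces a solution $v$ of a regular time-independent equation in $Q_{r/2}(X_0)$ with $|u-v|\le Cr^2\eta(Q)$. By Lemma \ref{lem:aut},
\[
\sup_{Q_{r/4}(X_0)}|v_t-\tau_Q|+r^\ba[v_t]_{C^\ba(Q_{r/4}(X_0))}\le C\big(E(Q)+\eta(Q)\big).
\]
Now (b) follows from Lemma \ref{lem:stab}. Using the slope $v_t(X_0)$ in $Q_{\mu r}(X_0)$, with $\mu\le1/4$, we also get
\[
E(Q_{\mu r}(X_0))\le C\mu^\ba E(Q)+C\mu^{-2}\eta(Q).
\]
To prove (a), we fix $\mu$ with $C\mu^{\ba-\gamma}\le1/2$ and iterate, starting from the bound $E\le C\cN$ for radii in $[\mu r_0,r_0]$.
\end{proof}

\section{Integrable Right-Hand Side}

Part (a) of Proposition \ref{prop:decay}, with $\gamma=0$, says that the averages of $u_t$ change by a controlled amount from one scale to the next. This alone would allow them to grow logarithmically at every point. Part (b) says that, at each scale, a fixed proportion of the points see no further growth. We combine the two by a stopping time argument of the type used by Str\"omberg \cite{St}.

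For a parabolic cube $R$ of side $l$, let $R^*=Q_{16\sqrt n\,l}(X_R)$, and let $a_R$ be the mean of $\partial_{l^2}u$ over the top face of $R$. Fix a cube $R_0$ with $X_{R_0}\in Q_{5/8}$ and $R_0^*$ admissible. We divide it dyadically, each cube having $2^{n+2}$ children, and put
\[
\cG(Y):=\sup\{E(R^*)+\eta(R^*):\ Y\in R,\ R\subset R_0\text{ dyadic}\}.
\]

\begin{theorem}\label{thm:dyadic}
If $1<q<\infty$ and $\cG\in L^q(R_0)$, then $u_t\in L^q(R_0)$ and
\[
\|u_t-a_{R_0}\|_{L^q(R_0)}\le Cq\|\cG\|_{L^q(R_0)}.
\]
\end{theorem}

\begin{proof}
Let $R$ be a dyadic cube of side $l$, let $R'$ be a child of $R$, and let $Y\in R$. By \eqref{eq:slope},
\begin{equation}\label{eq:jump}
|a_R-\tau_{R^*}|+|a_{R'}-a_R|+|\partial_{l^2/16}u(Y)-a_R|\le C\cG(Y).
\end{equation}
Proposition \ref{prop:decay}(b), applied to $R^*$, gives a set $\Gamma_R\subset Q_{l/2}(X_R)\subset R$ with $|\Gamma_R|\ge c|R|$, on which $\partial_hu\le a_R+C\cG$ for all $h<l^2/8$. Applying the last bound in \eqref{eq:jump} to smaller cubes, we obtain
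\begin{equation}\label{eq:stop}
a_{R''}\le a_R+C\cG(Y)\quad\text{if }Y\in\Gamma_R,\ Y\in R''\subset R,\ R''\text{ dyadic}.
\end{equation}

Let $T_k(Y)$ be the maximum of $a_R-a_{R_0}$ over the dyadic cubes of generation at most $k$ that contain $Y$. It is bounded and non-negative. For $s>0$, the set $\{T_k>s\}$ is a disjoint union of maximal cubes $R\ne R_0$ with $a_R-a_{R_0}>s$. By \eqref{eq:jump} for the parent of $R$, and by \eqref{eq:stop}, we have $T_k\le s+C_1\cG$ on $\Gamma_R$. Hence
\[
|\{T_k-C_1\cG>s\}|\le(1-c)|\{T_k>s\}|.
\]
Integrating against $qs^{q-1}\,ds$ gives $\|(T_k-C_1\cG)_+\|_q\le(1-c)^{1/q}\|T_k\|_q$. Therefore $\|T_k\|_q\le Cq\|\cG\|_q$. The same argument with $\Gamma^-$ bounds $a_{R_0}-a_R$.

Let $u_k$ be obtained from $u$ by averaging in $x$ over the bases of the cubes of generation $k$, and interpolating linearly between consecutive dyadic times. Then $u_k\to u$ uniformly, and $\partial_tu_k=a_R$ on each such cube $R$. We have shown that $\|\partial_tu_k-a_{R_0}\|_q\le Cq\|\cG\|_q$. Now let $k\to\infty$.
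\end{proof}

\begin{proof}[Proof of part (b) of Theorems \ref{thm:main} and \ref{thm:aut}]
Choose $\bar q\in(q_0,q)$ and, for Theorem \ref{thm:main}, choose $\alpha<\ba$ with $\kappa+\alpha\ge1$. Let $\mathbf M$ be the uncentered maximal operator on parabolic cylinders, and extend $f$ by zero. If $Y\in R$, then every cylinder $Q_s(X_R)\supset R^*$ contains $Y$. So \eqref{eq:eta1}, \eqref{eq:eta2} and Proposition \ref{prop:decay}(a) with $\gamma=0$ give
\[
\cG\le C\big(\cN+(\mathbf M|f|^{\bar q})^{1/\bar q}\big).
\]
The operator $\mathbf M$ is bounded on $L^{q/\bar q}$. We cover $Q_{1/2}$ by finitely many cubes $R_0$ of a fixed side, for which $|a_{R_0}|\le C\cN$. Theorem \ref{thm:dyadic} then gives the $L^q$ estimate.

If $f$ is bounded, then $\cG\le C(\cN+\sup|f|)$ for every $R_0$. Theorem \ref{thm:dyadic} bounds the mean oscillation of $u_t$ on all small cubes, and the $L^q$ estimate takes care of the others.
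\end{proof}

\section{H\"older Right-Hand Side}

The remaining estimates follow from the decay of the excess by Campanato's argument. In this section $\bar q=n+1$.

\begin{theorem}\label{thm:camp}
Let $\gamma\in(-2,\ba)$, $\gamma\ne0$, and $A\ge\cN$. Suppose that $\eta(Q_r(X))\le Ar^\gamma$ for all admissible cylinders. If $\gamma>0$, then $u_t$ exists pointwise and $\|u_t\|_{C^\gamma(Q_{1/2})}\le CA$. If $\gamma<0$, then $|u(x,t)-u(x,s)|\le CA|t-s|^{1+\gamma/2}$ in $Q_{1/2}$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:decay}(a), $E(Q_r(X))\le CAr^\gamma$. Write $\tau(X,r)=\tau_{Q_r(X)}$. By \eqref{eq:slope} we have $|\tau(X,r_0)|\le CA$ and
\[
|\partial_{r^2/2}u(X)-\tau(X,r)|+|\tau(X,r)-\tau(X',r')|\le CAr^\gamma
\]
whenever $Q_{r'}(X')\subset Q_r(X)$ and $r'\ge r/2$.

If $\gamma<0$, summing over dyadic radii gives $|\partial_{r^2/2}u|\le CAr^\gamma$, which is the claim.

If $\gamma>0$, then $\tau(X,r)$ converges as $r\to0$ to a limit $\tau(X)$, with $|\tau(X,r)-\tau(X)|\le CAr^\gamma$. Hence $\partial_hu\to\tau$ uniformly, so $\tau$ is continuous, $|\tau|\le CA$ and $u_t=\tau$. Let $X,X'$ be at parabolic distance $r\le r_0/2$, with $X$ the later point. Then $Q_r(X')\subset Q_{2r}(X)$, and so $|\tau(X)-\tau(X')|\le CAr^\gamma$.
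\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm:main} and \ref{thm:aut}]
For Theorem \ref{thm:main}, take the given $\gamma$ in part (a) and $\gamma=2\nu-2$ in part (c). In both cases $\gamma<\gamma_*$, so we can choose $\alpha\in(0,\ba)$ with $\kappa+\alpha-1\ge\gamma$. By \eqref{eq:eta1}, the hypothesis of Theorem \ref{thm:camp} holds with $A=C(\cN+\|f\|_{C^\gamma})$ and $A=C(\cN+\sup|f|)$, respectively. For Theorem \ref{thm:aut}(a), let $f_0$ in \eqref{eq:eta2} approximate $f(\cdot,t_0)$ uniformly.
\end{proof}

\section{Rough Dependence on Time}

Here we prove Theorem \ref{thm:sharp}(i), by perturbing a stationary solution with unbounded Hessian. We will use the following standard way to build an operator. Let $\Sigma\ni0$ be a set of symmetric matrices such that $\cM^-(M'-M'')\le0$ for all $M',M''\in\Sigma$. Then
\begin{equation}\label{eq:G}
G(M):=\sup_{M'\in\Sigma}\cM^-(M-M')
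\end{equation}
vanishes on $\Sigma$. It is finite since $G\le\cM^+$, and it is uniformly elliptic as a supremum of uniformly elliptic operators.

\begin{theorem}[Nadirashvili-Vl\u adu\c t \cite{NV}]\label{thm:NV}
Let $P_5$ be the Cartan isoparametric cubic on $\R^5$, normalized so that $|DP_5|^2=9|x|^4$. For every $\alpha\in(0,1)$, the function $U=P_5/|x|^{2-\alpha}$ is a viscosity solution in $B_1$ of a uniformly elliptic equation $G_0(D^2U)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
It suffices to take $n=5$, since we may add the Laplacian in further variables. Let $\alpha=2\nu-2\theta-1\in(0,1)$.

By Theorem \ref{thm:NV} and homogeneity, the cone $\Sigma=\{D^2U(x):x\ne0\}\cup\{0\}$ can be used in \eqref{eq:G}. As $\Sigma$ is a cone, the minimax theorem shows that
\[
G(M)=\sup_{M'\in\Sigma}\inf\{\tr(AM):\ \lambda I\le A\le\Lambda I,\ \tr(AM')\ge0\}.
\]
Since $|M|=\sup_{|A'|\le1}\tr(A'M)$, the operator
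\[
F(M,t):=G(M)+\tfrac\lambda2\,t_+^\theta\,|M|
\]
is a uniformly elliptic Isaacs operator for $t\le1$, with $C^\theta$ coefficients.

The function $U$ is odd and homogeneous of degree $1+\alpha<2$. So no $C^2$ function touches it at the origin, from either side. Also $|D^2U|\ge c_1|x|^{\alpha-1}$. Indeed, $D^2U(x)=0$ with $x\neq0$ would force $DU(x)=0$ and $U(x)=0$ by Euler's identity, and then $DP_5(x)=0$.

Let $u$ solve $u_t=F(D^2u,t)$ in $B_1\times(-1,1)$ with $u=U$ on the parabolic boundary. By uniqueness, $u=U$ for $t\le0$. Fix $\zeta\in C_c^\infty(B_2\times(1/2,2))$ with $\zeta=1$ on $\overline B_1\times\{1\}$. For $r\le1/2$, let $\phi=c\,r^{2\nu}\zeta(x/r,t/r^2)$. On the support of $\phi$, and for $x\ne0$,
\[
F(D^2U+D^2\phi,t)-\phi_t\ge c_2r^{2\theta+\alpha-1}-Cc\,r^{2\nu-2}\ge0
\]
if $c$ is small, independently of $r$. Outside the support, $F(D^2U,t)\ge0$. At $x=0$ there are no test functions. So $U+\phi$ is a subsolution, and $u\ge U+\phi$. Evaluating at $t=r^2$ gives \eqref{eq:bad}.
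\end{proof}

\section{Rough Dependence on Space}

This section proves Theorems \ref{thm:sharp}(ii) and \ref{thm:ell}. We construct a solution $V$ of a translation invariant equation which no test function can touch on a Cantor set $K$ of almost full dimension. The set $K$ carries a measure whose potential $w$ is smoother than $V$. The source of $w$ is then invisible to the viscosity inequalities for $V+w$, and a $C^\beta$ modification of the operator makes $V+w$ a solution.

We write $\delta^2_hV(x)=V(x+h)+V(x-h)-2V(x)$ for $h\in\R^n$.

\begin{theorem}\label{thm:cantor}
Let $m\ge6$ and $n=3m^3$. For every large integer $N$ there are exponents $\alpha,\varsigma\in(0,1)$, an open box $\Omega\subset\R^n$, a compact null set $K\subset\Omega$, a probability measure $\mu$ on $K$, a function $V\in C^1(\overline\Omega)\cap C^\infty(\Omega\setminus K)$, and a uniformly elliptic $G$ with $\lambda=1$ and $G(0)=0$, with the following properties. Here $\varrho=\dist(\cdot,K)$.
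\begin{enumerate}
\item[(a)] $G(D^2V)=0$ in $\Omega\setminus K$.
\item[(b)] $c\varrho^{\alpha-1}\le|D^2V|\le C\varrho^{\alpha-1}$ and $|D^3V|\le C\varrho^{\alpha-2}$ in $\Omega\setminus K$.
\item[(c)] For each $x\in K$ and each choice of sign there are arbitrarily small $h\ne0$ with $\pm\delta_h^2V(x)\ge c|h|^{1+\alpha}$.
\item[(d)] $cr^{n-\varsigma}\le\mu(B_r(x))\le Cr^{n-\varsigma}$ for $x\in K$ and $r\le1$.
\item[(e)] If $q(1-\alpha)\ge\varsigma$, then $|D^2V|^q$ is not integrable near any point of $K$.
\end{enumerate}
Moreover, $\alpha\to2/(m-2)$ and $\varsigma\to0$ as $N\to\infty$.
\end{theorem}

We split the variables into $m$ blocks. The $k$-th generation of the construction records the position of a point in the Hessian with respect to block $k$, as a matrix with zero diagonal. The next generation oscillates rapidly, but not in blocks $k$ and $k-1$, so it does not destroy this record. An additional label distinguishes points that occupy the same position in different boxes.

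\begin{proof}
In Steps 1--3, $C$ depends only on $m$. We first choose $\e>0$ small in terms of $m$, and then $N$ large. Put
\[
s=\frac1N,\quad\sigma=s^m,\quad\vartheta=\frac s2,\quad\ell=\frac{s^{m-2}}4,\quad A=\e\sigma,\quad a=\frac A{\ell^2}=16\e s^{4-m}.
\]
Since $m\ge6$, we have $a\vartheta\to\infty$ as $N\to\infty$. Define $\alpha$ and $\varsigma$ by $A=\ell^{1+\alpha}$ and $\ell^{-\varsigma}=4^n$. They have the stated limits, and $a=\ell^{\alpha-1}$.

\emph{Step 1: the building block.} Let $b=3m^2$, $D=mn$ and $I=[-1,1]^n$. We write $z\in\R^n$ as $(z^0,\dots,z^{m-1})$ with $z^j\in\R^b$, and we let $y\in[0,1]^D$. Denote the coordinates of $z^0$ by $\zeta_1,\dots,\zeta_b$, and group them into consecutive triples.

There are $b(b-3)/2\ge1+(n-b)+D$ pairs $i<j$ that do not lie in one triple. So to each entry $\xi$ of the vector $(1,z^1,\dots,z^{m-1},y)$ we can assign its own such pair $(i_\xi,j_\xi)$. Let
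\[
\Phi(z,y)=\sum_{i=1}^{b/3}\zeta_{3i-2}\zeta_{3i-1}\zeta_{3i}+\sum_\xi\xi\,\zeta_{i_\xi}\zeta_{j_\xi},\qquad\cL(z,y)=D^2_{z^0}\Phi(z,y).
\]
The matrix $\cL$ has zero diagonal. The constant $1$ and every coordinate of $(z,y)$ occur among its off-diagonal entries. Testing with the vectors $(e_i\pm e_j)/\sqrt2$, we obtain:
\begin{equation}\label{eq:L}
\begin{gathered}
\cL(z,y)\text{ has eigenvalues }\ge1\text{ and }\le-1,\\
\cL(z,y)-\cL(z',y')\text{ has eigenvalues }\ge d\text{ and }\le-d,
\end{gathered}
\end{equation}
where $d=|(z,y)-(z',y')|_\infty$. We fix $\chi\in C_c^\infty((-1,1)^n)$ with $\chi=1$ near $\frac12I$, and set $\Psi(z,y)=\chi(z)\Phi(z,y)$.

\emph{Step 2: the boxes.} Cut $\frac14I$ into closed congruent cells $\omega$ by dividing each coordinate of $z^1,\dots,z^{m-2}$ into $1/\sigma$ equal parts. The blocks $z^0$ and $z^{m-1}$ are not divided. There are $N^{(m-2)n}=(4\ell)^{-n}\le N^D$ cells, so we can give them distinct labels $y_\omega\in\{0,s,\dots,1-s\}^D$. If $\bar z$ is the center of $\omega$, then
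\[
T_\omega z=4\Big(\frac{z^1-\bar z^1}\sigma,\dots,\frac{z^{m-2}-\bar z^{m-2}}\sigma,\ z^{m-1},\ z^0\Big)
\]
maps $\omega$ onto $I$.

Each box of generation $k$ comes with an affine map $z_k$ onto $I$ and a label $y_k\in[0,1]^D$. Its \emph{core} is the set $\{z_k\in\frac14I\}$. Its children are the boxes $\{z_k\in\omega\}$, with
\[
z_{k+1}=T_\omega z_k,\qquad y_{k+1}=\vartheta y_k+y_\omega .
\]
There is one box of generation $0$. It is given by $y_0=0$ and $z_0^j=s^{\iota_j}x^j$, where $\iota_j=2j$ for $j\le m-2$ and $\iota_{m-1}=m-2$. We number the blocks of $x$ modulo $m$. By induction, on every box of generation $k$,
\begin{equation}\label{eq:zk}
z_k^j=\ell^{-k}s^{\iota_j}x^{k+j}+\text{constant}.
\end{equation}

Let $\Omega$ be the interior of the core of generation $0$. Let $K$ be the set of points that lie in a core of every generation. Define $\phi_k=A^k\Psi(z_k,y_k)$ on each box of generation $k$ and $\phi_k=0$ elsewhere, and put
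\[
V:=\sum_{k\ge0}\phi_k .
\]
Each $\phi_k$ is smooth, and $|D^j\phi_k|\le CA^k\ell^{-jk}$ for $j\le3$. In particular $V\in C^1$ and $|D^2\phi_k|\le Ca^k$.

For $x\in\Omega\setminus K$, let $J(x)$ be the last generation in which $x$ lies in a core. Near $x$, the functions $\phi_k$ with $k\ge J(x)+2$ vanish. So $V$ is smooth in $\Omega\setminus K$.

\emph{Step 3: differences of Hessians.} Let $D^2_k$ denote the Hessian in the block $x^k$. By \eqref{eq:zk},
\begin{equation}\label{eq:own}
D^2_k\phi_k=a^k\cL(z_k,y_k)\quad\text{where }z_k\in\tfrac12I .
\end{equation}
On the boxes of generation $k$ we have $\phi_{k+1}=A^{k+1}\Theta(z_k,y_k)$. Here $\Theta$ is the smooth function that equals $\Psi(T_\omega z,\vartheta y+y_\omega)$ for $z\in\omega$ and vanishes for $z\notin\frac14I$. Thus $D_k^2\phi_{k+1}=\e\sigma a^kD^2_{z^0}\Theta$. Since $z^0$ is not divided, $D^2_{z^0}\Theta$ is bounded by $C$ and has Lipschitz constant at most $C/\sigma$. Also, by \eqref{eq:zk}, the block $x^k$ enters $z_{k+2}$ with the factor $\ell^{-k-2}s^{2m-4}=16\ell^{-k}$. Hence
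\begin{equation}\label{eq:later}
|D_k^2\phi_{k+1}|\le C\e\sigma a^k,\qquad|D^2_k\phi_{k+2}|\le C\e^2\sigma^2a^k .
\end{equation}

Fix $x,x'\in\Omega\setminus K$ with $J:=J(x)\ge J(x')$. Let $\Delta_k=D^2\phi_k(x)-D^2\phi_k(x')$, and let
\[
\Delta=D^2V(x)-D^2V(x')=\sum_{k\le J+1}\Delta_k .
\]
If both points lie in boxes of generation $k$, let $d_k=|(z_k,y_k)-(z_k',y_k')|_\infty$, where primes refer to $x'$. Then $|\Delta_k|\le Ca^kd_k$. The properties of $\Theta$ give
\begin{equation}\label{eq:next}
|D_k^2\phi_{k+1}(x)-D_k^2\phi_{k+1}(x')|\le C\e a^kd_k,\qquad|\Delta_{k+1}|\le C_Na^kd_k ,
\end{equation}
where $C_N$ may depend on $N$.

We claim that $d_{i+1}\ge\vartheta d_i$ for $i<k$. If $z_i$ and $z_i'$ belong to the same cell $\omega$, this holds because $T_\omega$ expands distances and the labels contract by exactly $\vartheta$. Otherwise $|y_{i+1}-y_{i+1}'|_\infty\ge s-\vartheta=\vartheta$, while $d_i\le1$. The claim gives
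\begin{equation}\label{eq:old}
\sum_{i<k}|\Delta_i|\le C(a\vartheta)^{-1}a^kd_k .
\end{equation}

We now show that, for some $c_0>0$ independent of $x$ and $x'$,
\begin{equation}\label{eq:hyp}
\Delta\text{ has eigenvalues }\ge c_0|\Delta|\text{ and }\le-c_0|\Delta| .
\end{equation}
It suffices to find such eigenvalues in one diagonal block. There are three cases.

\emph{Case 1: $x'$ lies in a box of generation $J$, and $z_J'\in\frac12I$.} By \eqref{eq:own}, \eqref{eq:next} and \eqref{eq:old}, block $J$ of $\Delta$ equals $a^J(\cL(z_J,y_J)-\cL(z_J',y_J'))$ up to an error $C(\e+(a\vartheta)^{-1})a^Jd_J$. By \eqref{eq:L}, it has eigenvalues of both signs of size at least $a^Jd_J/2$. On the other hand, $|\Delta|\le C_Na^Jd_J$.

\emph{Case 2: $x'$ lies in a box of generation $J$, and $z'_J\notin\frac12I$.} Then $J\ge1$, and both points lie in cores of generation $k=J-1$. We have $d_k\ge\sigma/16$. Otherwise, as $z_J=T_\omega z_k\in\frac14I$ and $T_\omega$ has Lipschitz constant $4/\sigma$, we would get $z_J'=T_\omega z_k'\in\frac12I$. We argue as in Case 1, using block $k$. The one additional term is $\Delta_{k+2}$. By \eqref{eq:later}, its block $k$ is at most $C\e^2\sigma^2a^k\le C\e a^kd_k$. Finally, $|\Delta|\le Ca^{k+2}\le C_Na^kd_k$.

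\emph{Case 3: $x'$ lies in no box of generation $J$.} Then $|D^2V(x')|\le Ca^{J-1}$. By \eqref{eq:own} and \eqref{eq:later},
\begin{equation}\label{eq:single}
|D_J^2V(x)-a^J\cL(z_J,y_J)|\le C(a^{-1}+\e\sigma)a^J .
\end{equation}
So block $J$ of $\Delta$ has eigenvalues of both signs of size at least $a^J/2$, while $|\Delta|\le Ca^{J+1}$.

This proves \eqref{eq:hyp}. The estimate \eqref{eq:single} holds at every $x\in\Omega\setminus K$. Hence $D^2V(x)$ itself satisfies \eqref{eq:hyp}, and $a^J/2\le|D^2V(x)|\le Ca^{J+1}$.

\emph{Step 4: conclusion.} Constants may now depend on $N$. Take $\lambda=1$ and $\Lambda=\sqrt n/c_0$. By \eqref{eq:hyp}, the set $\Sigma=D^2V(\Omega\setminus K)\cup\{0\}$ can be used in \eqref{eq:G}. This gives $G$ and (a).

Boxes of generation $k$ have sides comparable to $\ell^k$, and each core meets $K$. Also $K$ is contained in the cores of generation $k+2$, which are at distance at least $c\ell^k$ from the complement of the cores of generation $k+1$. Hence $\varrho(x)$ is comparable to $\ell^{J(x)}$, and (b) follows.

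For (c), let $x\in K$ and $h=\ell^ke/4$, where $e$ is a unit vector in block $k$. Between $x-h$ and $x+h$ we have $z_k\in\frac12I$, so $\phi_k$ is a cubic polynomial there. Thus $\delta_h^2\phi_k(x)=|h|^2a^k\cL(z_k,y_k)e\cdot e$. With constants depending only on $m$, the earlier generations contribute at most $C|h|^2a^{k-1}$. The later ones contribute at most $CA^{k+1}=16CA|h|^2a^k$. By \eqref{eq:L} we can choose $e$ so that $\pm\delta^2_hV(x)\ge|h|^2a^k/2\ge c|h|^{1+\alpha}$.

For (d), let $\mu$ give mass $(4\ell)^{nk}=\ell^{k(n-\varsigma)}$ to each box of generation $k$.

Finally, the cores of generation $k$ fill a proportion $c\,4^{-nk}$ of any given box of an earlier generation. So $|K|=0$, and the integral of $|D^2V|^q$ over such a box dominates a tail of the series $\sum_k(a^q4^{-n})^k$. This series diverges if $q(1-\alpha)\ge\varsigma$, which proves (e).
\end{proof}

Next we modify $G$ so that it becomes the Laplacian, centered at $D^2V(x)$, in a neighborhood of that matrix.

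\begin{lemma}\label{lem:F}
In the setting of Theorem \ref{thm:cantor}, let $\beta\in(0,1/2)$ and
\begin{equation}\label{eq:xi}
0<\xi\le1-\alpha-\frac\beta{1-\beta}.
\end{equation}
There are $\tau'>0$ and a uniformly elliptic $F(M,x)$, $x\in\Omega$, such that $F(0,x)=0$, $|F(M,x)-F(M,y)|\le L|x-y|^\beta|M|$, and
\begin{equation}\label{eq:lap}
F(D^2V(x)+M,x)=\tr M\quad\text{if }x\notin K\text{ and }|M|\le\tau'\varrho(x)^{-\xi}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\xi<1-\alpha$, by (b) we can fix $\tau>0$ with $4\tau\varrho^{-\xi}\le|D^2V|$ in $\Omega\setminus K$. For $x\in K$ put $F=G$. For $x\notin K$ put
\begin{align*}
g(M,x)&=\big(\tau\varrho(x)^{-\xi}-\tfrac12|M-D^2V(x)|\big)_+,\\
F(M,x)&=\max\big\{G(M)-g,\ \min\{\tr(M-D^2V(x)),\,G(M)+g\}\big\}.
\end{align*}
The three operators in this formula are elliptic with constants $1/2$ and $\Lambda+1/2$, and hence so is $F$. If $|M-D^2V|\le\tau'\varrho^{-\xi}$ with $\tau'$ small, then $|G(M)|+|\tr(M-D^2V)|\le g$ by (a). This gives \eqref{eq:lap}.

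Fix $M$ and let $Z(x)=F(M,x)-G(M)$, so that $|Z|\le g$. Where $g>0$ we have $\frac12|D^2V|\le|M|\le\frac32|D^2V|$. In particular $F(0,x)=0$. If $M\ne0$, then $Z$ vanishes unless $\varrho(x)$ is comparable to $r:=|M|^{-1/(1-\alpha)}$. So we may assume that $r\le C$. Off $K$, the local Lipschitz constant of $Z$ is at most $C(\varrho^{\alpha-2}+\varrho^{-\xi-1})\le C\varrho^{\alpha-2}$. As $\Omega$ is convex,
\[
\sup|Z|\le Cr^{-\xi},\qquad\operatorname{Lip}Z\le Cr^{\alpha-2}.
\]
Condition \eqref{eq:xi} says that $(1-\beta)\xi+(2-\alpha)\beta\le1-\alpha$. Therefore
\[
[Z]_{C^\beta}\le Cr^{-(1-\beta)\xi-(2-\alpha)\beta}\le Cr^{\alpha-1}=C|M| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Let $\xi=2-2\nu$, so that $0<\xi<1-\beta/(1-\beta)$. Choose $m$, and then $N$, so large that \eqref{eq:xi} holds and $\varsigma\le\xi$. Take $F$ from Lemma \ref{lem:F}.

Fix $x_0\in K$ and let $d\mu'=|x-x_0|^{\varsigma-\xi}d\mu$. By (d), $\mu'(B_r(x))\le Cr^{n-\xi}$ for all $x$ and $r$, and $\mu'(B_r(x_0))\ge cr^{n-\xi}$ for $r\le1$. Let $v(\cdot,s)=e^{s\Delta}\mu'$. The $j$-th derivatives of the heat kernel at $z$ are bounded by $C(\sqrt s+|z|)^{-n-j}$. Summing over dyadic annuli we get
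\[
|D^jv(x,s)|\le C\big(\sqrt s+\varrho(x)\big)^{-j-\xi},\qquad j=0,1,2 .
\]
For a small $\tau''>0$ set
\[
w(x,t)=\tau''\int_0^{t_+}v(x,s)\,ds .
\]
This function is continuous. It is a smooth solution of the heat equation in $(\Omega\setminus K)\times\R$, and
\begin{equation}\label{eq:w}
\begin{gathered}
|D^2w|\le C\tau''\varrho^{-\xi},\\
|\delta_h^2w|\le C\int_0^\infty\min\{s^{-\xi/2},|h|^2s^{-1-\xi/2}\}\,ds\le C|h|^{2-\xi}.
\end{gathered}
\end{equation}

Let $u=V+w$, with $C\tau''\le\tau'$. For $x\notin K$, \eqref{eq:lap} gives $u_t=\Delta w=F(D^2u,x)$ classically. For $x\in K$ we use (c), \eqref{eq:w} and $2-\xi>1+\alpha$. They show that $|h|^{-2}\delta_h^2u(x,t)$ is unbounded above and below as $h\to0$. So no test function touches $u$ at $(x,t)$, from either side. Thus $u$ is a viscosity solution in $\Omega\times\R$.

If $|x-x_0|^2\le t\le1$ and $t/2\le s\le t$, then
\[
v(x,s)\ge ct^{-n/2}\mu'(B_{\sqrt t}(x_0))\ge ct^{-\xi/2}.
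\]
Hence $w(x,t)\ge ct^\nu$. A translation and a dilation give \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
For (a), fix any $\nu\in(\frac1{2(1-\beta)},1)$ and keep the notation of the last proof. Take a ball $B=B_r(x_0)$ with $\overline B\subset\Omega$, and let $\mu''$ be the restriction of $\mu'$ to $B_{r/2}(x_0)$. Let $w>0$ be the Green potential of $\mu''$ in $B$. It differs from $\int_0^\infty e^{s\Delta}\mu''\,ds$ by a function that is smooth on $\overline B$. So its small multiples satisfy the bounds in \eqref{eq:w}. It is harmonic off $K$ and vanishes on $\partial B$. As before, $V+\tau w$ solves $F(D^2u,x)=0$ in $B$ for every small $\tau$. All of these solutions equal $V$ on $\partial B$.

For (b), take $m=6$ and $N$ so large that $q(1-\alpha)\ge\varsigma$. By (a) and (c) of Theorem \ref{thm:cantor}, $V$ is a viscosity solution of $G(D^2V)=0$, and (e) applies. In both parts we conclude by rescaling a ball centered on $K$.
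\end{proof}

\section{Appendix}

We prove here the three auxiliary lemmas used in Section \ref{sec:freeze}. The first is the Lipschitz estimate of Ishii and Lions \cite{IL}, written for an ordered pair of functions.

\begin{lemma}\label{lem:lip}
Let $G$ be uniformly elliptic, with $|G(M,p,x,t)-G(M,p,y,t)|\le|x-y|^\beta(1+|M|+|p|)$ for some $\beta\in(0,1]$. Let $\underline u\le\overline u$ be a continuous subsolution and supersolution of $w_t=G$ in $Q_1$, both bounded by $C_0$. Then
\[
\underline u(x,t)-\overline u(y,t)\le A|x-y|\quad\text{for }(x,t),(y,t)\in Q_{3/4},
\]
where $A$ depends only on $n,\lambda,\Lambda,\beta,C_0$.
\end{lemma}

\begin{proof}
Let $\varphi(s)=s-\frac14s^{1+\beta/2}$, so that $s/2\le\varphi(s)\le s$ on $[0,2]$. Fix $(x_0,t_0)\in Q_{3/4}$. It suffices to show that
\[
\underline u(x,t)-\overline u(y,t)-A\varphi(|x-y|)-A_0\big(|x-x_0|^2+|t-t_0|^2\big)\le0 .
\]
Suppose not. For $A_0=512C_0$ and $A$ large, the positive maximum is attained at a point with $|x-x_0|,|t-t_0|\le1/16$ and $d:=|x-y|\le4C_0/A$. We have $d>0$ because $\underline u\le\overline u$.

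Let $e=(x-y)/d$, and let $Z$ be the Hessian of $A\varphi(|\cdot|)$ at $x-y$. Then $|Z|\le CA/d$ and $Ze=A\varphi''(d)e$. The theorem on sums, with parameter $d/A$, gives matrices $Y_1,Y_2$ with $|Y_2|\le CA/d$ and
\[
Y_1\xi\cdot\xi-Y_2\xi'\cdot\xi'\le\big(Z+\tfrac{2d}AZ^2\big)(\xi-\xi')\cdot(\xi-\xi').
\]
Thus $Y_1\le Y_2$. Since $d|\varphi''(d)|\le1/4$, taking $\xi=-\xi'=e$ gives
\[
(Y_1-Y_2)e\cdot e\le2A\varphi''(d)=-cAd^{\beta/2-1}.
\]
Subtracting the viscosity inequalities, we get
\[
-CA_0\le\cM^+(Y_1-Y_2)+d^\beta(1+|Y_2|+A)\le-cAd^{\beta/2-1}+CAd^{\beta-1}.
\]
This is impossible for large $A$, as $d\le4C_0/A$.
\end{proof}

The second lemma is the usual argument with difference quotients, as in \cite[Section 5.3]{CC} and \cite{W2}. We need to know that it involves only the oscillation of $v$ in time.

\begin{lemma}\label{lem:aut}
Let $H=H(M,p,x)$ be regular, and let $v$ be a bounded solution of $v_t=H(D^2v,Dv,x)$ in $Q_1$. For every $\tau\in\R$,
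\[
\|v_t-\tau\|_{C^\ba(Q_{1/2})}\le C\sup_{(x,t),(x,s)\in Q_1}|v(x,t)-v(x,s)-\tau(t-s)| ,
\]
with $C$ universal. If $H=H(M)$, then also $\|Dv\|_{C^\ba(Q_{1/2})}\le C\sup_{Q_1}|v|$.
\end{lemma}

\begin{proof}
Call the supremum $S_0$. The functions $z_h=\partial_hv-\tau$ satisfy $\cP^+z_h\le0\le\cP^-z_h$ and $|z_h|\le S_0/h$. Let $d(X)=\min\{1-|x|,\sqrt{1+t}\}$. For $h_0>0$ let
\[
S=\sup\{d(X)^2|z_h(X)|:\ h_0\le h\le d(X)^2/2\}<\infty .
\]
Fix $X$, write $d=d(X)$, and let $\mu\le1/32$. If $h\ge\mu d^2$, then $d^2|z_h(X)|\le S_0/\mu$. If $h_0\le h<\mu d^2$, then $|z_h|\le4S/d^2$ in $Q_{d/2}(X)$, and Theorem \ref{thm:KS} gives
\[
|z_h(X)-z_{2h}(X)|=\tfrac12|z_h(x,t)-z_h(x,t-h)|\le C(h/d^2)^{\ba/2}S/d^2 .
\]
We sum over $h,2h,4h,\dots$ until the step reaches $\mu d^2$. This gives $S\le S_0/\mu+C\mu^{\ba/2}S$. For a small universal $\mu$ we obtain $S\le CS_0$, independently of $h_0$.

By Theorem \ref{thm:KS} again, $\|z_h\|_{C^\ba(Q_{1/2})}\le CS_0$ for all small $h$. Letting $h\to0$ proves the first claim. The second is classical, and follows in the same way from difference quotients in $x$.
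\end{proof}

The last lemma extracts a bound on time differences from the contact set.

\begin{lemma}\label{lem:contact}
Let $w\in C(\overline Q_1)$ satisfy $|w|\le1$ and $\cP^-w\ge-1$ in $Q_1$. There is a set $\Gamma\subset Q_1\cap\{t\ge-1/2\}$ with $|\Gamma|\ge c$, on which $\partial_hw\le C$ for all $0<h<1/2$. The constants are universal.
\end{lemma}

\begin{proof}
The function $\tilde w=-e^{-1-w}$ takes values in $[-1,0]$. Since $-1-\Lambda|p|+\lambda|p|^2\ge-C$ for all $p$, it satisfies $\tilde w_t-\cM^-(D^2\tilde w)\ge-C$. Let
\[
z=\tilde w+4(|x|^2-t)-1 .
\]
Then $z>0$ on $\partial_pQ_1$ and $z(0,0)\le-1$. By Theorem \ref{thm:ABP}, the set $\Gamma=\{z=\Gamma_z\}\cap Q_1$ has measure at least $c$. On $\Gamma$ we have $z\le0$, and hence $t\ge-1/2$. Moreover,
\[
z(x,t-h)\ge\Gamma_z(x,t-h)\ge\Gamma_z(x,t)=z(x,t)\quad\text{on }\Gamma .
\]
This means that $\partial_h\tilde w\le4$, and so $\partial_hw\le4e^2$.
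\end{proof}

\end{document}
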